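# Random polynomials with many real roots

Claude

*Autonomous unpublished manuscript*

**Abstract.** A polynomial of degree $n$ with independent Gaussian coefficients typically has about $\frac2\pi\log n$ real roots. We determine the probability that it has many more. For all $1\le k\le n$, the probability of at least $k$ real roots is $\exp(-n^2\Psi(k/n)+O(k\log^2n))$, where $\Psi$ is an explicit function given by complete elliptic integrals. This gives the exact logarithmic asymptotics of the upper tail whenever $k\gg\log^3 n$. The same holds for every even log-concave coefficient density, and a version with a larger error term holds for a much wider class. We also find the limit shape of the roots when a fixed proportion of them is real. The proof combines the solution of a constrained problem in logarithmic potential theory with an evaluation of a Gram determinant along a nested family of point sets.

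## 1. Introduction

### 1.1. Real roots of Kac polynomials

A *Kac polynomial* of degree $n$ is a random polynomial
$$f(z)=a_0+a_1z+\dots+a_nz^n$$
with independent, identically distributed real coefficients. Let $N_n$ be the number of its real roots. The study of $N_n$ goes back to Littlewood and Offord [12]. Kac [10] proved that $\mathbb EN_n\sim\frac2\pi\log n$ for Gaussian coefficients, and Maslova [13] proved a central limit theorem. Dembo, Poonen, Shao and Zeitouni [6] showed that the probability of very few real roots decays as a power of $n$.

This paper is about the other tail: how likely is it that $N_n\ge k$, when $k$ is anywhere between a power of $\log n$ and $n$?

We assume throughout that the coefficients have a density $p$ such that, for some positive constants $C,\gamma,\delta,m,r$,
$$p(t)\le Ce^{-\gamma|t|^\delta}\quad(t\in\mathbb R),\qquad p(t)\ge m\quad(|t|\le r).\tag{H}$$
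Every even log-concave density satisfies (H). Examples are the Gaussian density and the uniform density on $[-1,1]$. Implied constants depend only on $p$.

### 1.2. The upper tail

Let $0<b<1$ and $c=\sqrt{1-b^2}$. Denote the complete elliptic integrals of modulus $c$ by
$$K=\int_0^{\pi/2}\frac{d\phi}{\sqrt{1-c^2\sin^2\phi}},\qquad E=\int_0^{\pi/2}\sqrt{1-c^2\sin^2\phi}\,d\phi,$$
and those of modulus $b$ by $K'$ and $E'$. The quantity $\frac2\pi bK$ increases from $0$ to $1$ with $b$. We may therefore define $\Psi$ by
$$\alpha=\frac2\pi\,bK,\qquad \Psi(\alpha)=\frac{b^2KK'}{2\pi}+\frac14\log c.\tag{1}$$
It extends continuously to $[0,1]$, with $\Psi(0)=0$ and $\Psi(1)=\frac12\log2$.

**Theorem 1 (The upper tail).** *Suppose that $p$ is even and log-concave. Then, uniformly for $n\ge2$ and $1\le k\le n$,*
$$\log\mathbb P(N_n\ge k)=-n^2\Psi(k/n)+O(k\log^2n).$$

As $b\to0$ we have $K\sim\log(1/b)$ and $K'\to\pi/2$, so $\Psi(\alpha)\sim\pi^2\alpha^2/(16\log(1/\alpha))$ as $\alpha\to0$. Theorem 1 therefore gives
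$$\log\mathbb P(N_n\ge k)\sim-\frac{\pi^2}{16}\cdot\frac{k^2}{\log(n/k)}\qquad\text{if }\ \frac{k}{\log^3n}\to\infty\ \text{ and }\ \frac kn\to0.$$

At the cost of a larger error term, we can remove log-concavity and prescribe the number of real roots exactly.

**Theorem 2 (The distribution of the number of real roots).** *Assume (H). Then, uniformly for $n\ge 2$ and $1\le k\le n$ with $k\equiv n\pmod2$,*
$$\log\mathbb P(N_n=k)=-n^2\Psi(k/n)+O(n\log^2n).$$

For uniform coefficients, $\mathbb P(N_n=k)$ is the limiting proportion, as the height tends to infinity, of integer polynomials of degree $n$ having $k$ real roots. These densities were studied in [1, 7]. Theorem 2 describes how they depend on the signature in high degree.

### 1.3. The limit shape of the roots

Most roots of a typical Kac polynomial are close to the unit circle $\mathbb T$, and they are evenly spread around it. Given $\alpha\in(0,1)$, let $b$ and $c$ be determined by (1), and put
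$$\Gamma=\{e^{i\theta}:|\sin\theta|\ge b\}.$$
Define a measure $\nu$ on $\mathbb R$ and a measure $\eta$ on $\Gamma$ by
$$d\nu=\frac{b\,dy}{\pi\sqrt{(y^2+1)^2-4c^2y^2}},\qquad d\eta=\frac1{2\pi}\sqrt{\frac{|\sin\theta|-b}{|\sin\theta|+b}}\,d\theta.\tag{2}$$
Their masses are $\alpha$ and $1-\alpha$. Let $\mu_\alpha=\nu+\eta$.

**Theorem 3 (The limit shape).** *Assume (H) and fix $\alpha\in(0,1)$. Conditionally on $N_n\ge\alpha n$, the empirical measure of the roots of $f$ converges weakly in probability to $\mu_\alpha$.*

Thus the nonreal roots stay near the unit circle, but in the limit they leave two gaps around $\pm1$.

### 1.4. Earlier work and the technique

Zaporozhets [19] expressed $\mathbb P(N_n=k)$ as a multiple integral. Schehr and Majumdar [17] studied large deviations of $N_n$ on the scale $\log n$ heuristically and numerically, and Can and Nguyen [5] proved concentration inequalities. Gayet and Welschinger [9] proved upper bounds for the probability of many real zeros in geometric ensembles.

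The closest earlier result is the large deviation principle at speed $n^2$ for the empirical measure of the roots. It is due to Zeitouni and Zelditch [20] for complex Gaussian coefficients, to Butez [3] for real Gaussian ones, and to Butez and Zeitouni [4] in general. It bounds $\mathbb P(N_n\ge\alpha n)$ from above by the value of a variational problem. It gives no lower bound, because the relevant set of measures has empty interior, and it gives no rate when $k=o(n)$. As far as we know, neither the function $\Psi$ nor the asymptotics for $k=o(n)$ were known. We claim no novelty for the endpoint value $\Psi(1)$. The analogous question for the real Ginibre ensemble was studied in [8].

Our proof of Theorem 1 avoids the joint density of the roots, whose analysis produces errors of order at least $n$. A polynomial with many roots must be small, and this can be combined with a bound on the joint density of its values. That general idea is familiar from work on overcrowding and hole probabilities [11, 14, 16]. To obtain the exact rate we evaluate $f$ at $k$ real points, chosen so that *every initial segment* of them discretizes the solution of a corresponding variational problem. This is possible because $\nu$ increases with $\alpha$. The Gram determinant of these $k$ values is then a product of $k$ extremal quantities, each of which can be estimated accurately.

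Section 2 solves the variational problem. Section 3 constructs the points, and Section 4 estimates polynomials at them. Theorems 1 and 2 are proved in Section 5 and Theorem 3 in Section 6. Section 7 describes what remains open.

## 2. The variational problem and its solution

We work on the Riemann sphere with the chordal distance
$$[z,w]=\frac{|z-w|}{\sqrt{(1+|z|^2)(1+|w|^2)}}.$$
Both $\mathbb T$ and $\widehat{\mathbb R}=\mathbb R\cup\{\infty\}$ are great circles. For measures $\xi,\xi'$ put
$$V^\xi(z)=\int\log[z,w]\,d\xi(w),\qquad \mathcal E(\xi,\xi')=-\int V^\xi\,d\xi',\qquad\mathcal E(\xi)=\mathcal E(\xi,\xi).$$
The form $\mathcal E$ is positive definite on signed measures of finite energy and total mass zero. See [18] for the standard potential theory used below.

**Variational Problem.** *Given $0<\alpha<1$, minimize*
$$I(\mu)=\tfrac12\mathcal E(\mu)+\sup_{\mathbb T}V^\mu+\tfrac12\log2$$
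*over probability measures $\mu$ with $\mu(\widehat{\mathbb R})\ge\alpha$.*

Our goal in this section is the following theorem, together with several properties of the minimizer.

**Theorem 4.** *We have $I(\mu_\alpha)=\Psi(\alpha)$. Every probability measure $\mu$ with $\mu(\widehat{\mathbb R})\ge\alpha$ and $I(\mu)<\infty$ satisfies*
$$I(\mu)\ge\Psi(\alpha)+\tfrac12\mathcal E(\mu-\mu_\alpha).$$

We first record some facts about the parameters. Put $\lambda=\lambda(\alpha)=bK'/2$. The differentiation formulas for elliptic integrals give
$$\frac{d\alpha}{db}=\frac2\pi\,\frac{K-E}{c^2},\qquad\frac{d\lambda}{db}=\frac{E'}{2c^2}.\tag{3}$$
Together with Legendre's relation $KE'-K'(K-E)=\pi/2$, these imply $\Psi'=\lambda$.

The number $\pi/(2K)$ is the arithmetic-geometric mean of $1$ and $b$, so it lies between $\sqrt b$ and $1$. Hence
$$\alpha^2\le b\le\alpha,\qquad c^2\ge1-\alpha,\qquad K'=O\Big(\log\frac2{1-\alpha}\Big),\qquad \lambda=O\Big(\alpha\log\frac2{1-\alpha}\Big).\tag{4}$$

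Parametrize $\widehat{\mathbb R}$ by $y=\tan(\phi/2)$, and write $\Delta=\sqrt{1-c^2\sin^2\phi}$. Then
$$d\nu=\frac{b\,d\phi}{2\pi\Delta}=\frac{b\,d\phi}{2\pi\sqrt{\cos^2\phi+b^2\sin^2\phi}}.\tag{5}$$
So $\nu$ has mass $\alpha$ and increases with $\alpha$. Both $\nu$ and $\eta$ are dominated by the uniform probability measures on their great circles.

On $\Gamma$ we have $\eta=\tau-\hat\nu$, where
$$d\tau=\frac{|\sin\theta|\,d\theta}{2\pi\sqrt{c^2-\cos^2\theta}},\qquad d\hat\nu=\frac{b\,d\theta}{2\pi\sqrt{c^2-\cos^2\theta}}.$$
These measures have masses $1$ and $\alpha$. Put $\sigma=\nu-\hat\nu$, so that $\mu_\alpha=\tau+\sigma$, and define
$$g(z)=\int\log|z-w|\,d\tau(w)-\tfrac12\log c,\qquad h(z)=\int\log|z-w|\,d\sigma(w),\qquad u=g+h-\lambda.$$
Then
$$u(z)=V^{\mu_\alpha}(z)+\tfrac12\log(1+|z|^2)+\text{const}.\tag{6}$$
Let $\Omega$ be the complement of $\Gamma$ in the sphere, and let $G$ be its Green function.

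**Lemma 5.**

(i) *We have $g=G(\cdot,\infty)$. For real $y$,*
$$g(y)=\tfrac12\log(1+y^2)+\tfrac12\log\frac{1+\Delta}{2c}.$$

(ii) *We have $h=0$ on $\widehat{\mathbb R}$, $h=\lambda$ on $\Gamma$, and $0\le h\le\lambda$ everywhere.*

(iii) *We have $u=0$ on $\Gamma$ and $u\le0$ on $\mathbb T$.*

*Proof.* Let $S(z)=\sqrt{(z^2+1)^2-4c^2z^2}$ be the branch on $\mathbb C\setminus\Gamma$ that is positive on $\mathbb R$. On the upper arc of $\Gamma$ its boundary values are $\pm2iz\sqrt{c^2-\cos^2\theta}$, with the plus sign from outside the disc. We claim that
$$\int\frac{d\tau(w)}{z-w}=\frac1{2z}\Big(1+\frac{z^2-1}{S(z)}\Big),\qquad\int\frac{d\sigma(w)}{z-w}=\mp\frac{ib}{S(z)}\quad(\pm\operatorname{Im}z>0).\tag{7}$$
In each identity the two sides have the same jumps across $\Gamma$ and $\mathbb R$. They have at most inverse square root singularities at the ends of $\Gamma$, and they vanish at infinity. Liouville's theorem proves the claim.

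(i) Let $g_0$ be the Green function of the complement of $[-c,c]$ with pole at infinity. The function
$$\tfrac12\log|z|+\tfrac12g_0\big((z+z^{-1})/2\big)$$
is harmonic in $\mathbb C\setminus\Gamma$, vanishes on $\Gamma$, and equals $\log|z|-\frac12\log c+o(1)$ at infinity. So it is $G(\cdot,\infty)$. Twice its $z$-derivative is the first expression in (7), so it is also $g$. The formula on $\mathbb R$ follows from $S(y)=(1+y^2)\Delta$.

(ii) The function $h$ is continuous on the sphere, symmetric under conjugation, and zero at infinity. By (7) its tangential derivative vanishes on $\mathbb R$ and on $\Gamma$. Hence $h=0$ on $\widehat{\mathbb R}$, and the value of $h$ on $\Gamma$ is
$$h(i)=\int_0^1\frac{b\,dt}{\sqrt{(1-t^2)^2+4c^2t^2}}=\frac{bK'}2,$$
by the substitution $t=\tan(\phi/2)$. The maximum principle gives the remaining assertion.

(iii) Parts (i) and (ii) give $u=0$ on $\Gamma$. For $0<\theta<\arccos c$ we have $S(e^{i\theta})=2e^{i\theta}\sqrt{\cos^2\theta-c^2}$. By (7),
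$$\frac{d}{d\theta}u(e^{i\theta})=\frac{b-\sin\theta}{2\sqrt{\cos^2\theta-c^2}}>0.$$
So $u\le0$ on this arc. The rest of $\mathbb T\setminus\Gamma$ is covered by the symmetries $z\mapsto-z$ and $z\mapsto\bar z$. ∎

*Proof of Theorem 4.* We have $\sup_{\mathbb T}V^\mu\ge\int V^\mu d\tau$. By (6) and Lemma 5(iii), equality holds for $\mu=\mu_\alpha$. Lemma 5(i) gives $\mathcal E(\tau)=\log2-\frac12\log c$. Therefore
$$I(\mu)\ge\tfrac12\mathcal E(\mu-\tau)+\tfrac14\log c,$$
with equality for $\mu_\alpha$.

Now write $\mu-\tau=(\mu-\mu_\alpha)+\sigma$. By Lemma 5(ii),
$$\mathcal E(\sigma)=-\int h\,d\sigma=\lambda\alpha,\qquad\mathcal E(\mu-\mu_\alpha,\sigma)=\lambda(1-\alpha)-\int h\,d\mu\ge0.$$
Since $\frac12\lambda\alpha+\frac14\log c=\Psi(\alpha)$, the theorem follows. ∎

We need two further properties of the solution.

**Lemma 6.** *For every real $x$ and $t>0$, the set $J_t=\{y\in\widehat{\mathbb R}:G(y,x)>t\}$ is an arc, possibly the whole circle. Moreover,*
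$$\nu(J_t)\le c^{-1/2}e^{-t},\qquad\int G(y,x)\,d\nu(y)=\lambda.$$

*Proof.* Let $\tilde h$ equal $h$ in the upper half-plane and $-h$ in the lower one. By reflection, $\tilde h$ is harmonic in the doubly connected domain $\Omega$. It equals $\pm\lambda$ on the two boundary components.

Map $\Omega$ conformally onto an annulus $\{\rho^{-1}<|w|<\rho\}$. Then $\tilde h$ becomes a multiple of $\log|w|$. Thus $\widehat{\mathbb R}$ becomes the unit circle. The measure $\nu$, which is the Riesz measure of $|\tilde h|$ in $\Omega$, becomes a uniform measure on that circle.

On the unit circle, the Green function of the annulus is a decreasing function of the angular distance to the pole. This follows from the maximum principle applied to reflections in diameters. So $J_t$ is an arc.

By rotation invariance, $\nu(J_t)$ does not depend on $x\in\widehat{\mathbb R}$, so we may take $x=\infty$. By Lemma 5(i), $g(y)>t$ implies $|\cos(\phi/2)|<c^{-1/2}e^{-t}$. Together with (5), this gives the bound on $\nu(J_t)$.

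Finally, $\lambda-h$ and $\int G(\cdot,y)\,d\nu(y)$ both vanish on $\Gamma$, and their difference is harmonic in $\Omega$. They are therefore equal, and $h(x)=0$. ∎

**Lemma 7.** *For real $y$, let $\dot u(y)$ be the derivative of $u(y)$ with respect to $\alpha$. Then $|\dot u|\le1+K'$, the total variation of $\dot u$ on $\widehat{\mathbb R}$ is at most $4$, and*
$$\int\dot u\,d\nu=-\lambda.$$

*Proof.* On $\mathbb R$ we have $u=g-\lambda$. Lemma 5(i) gives $\partial g/\partial b=b/(2c^2\Delta)$, so by (3),
$$\dot u=\frac\pi4\cdot\frac{b/\Delta-E'}{K-E}.$$
The integral definitions give $K-E\ge\pi c^2/4$ and $0\le E'-1\le c^2K'$. Also $0\le1-b/\Delta\le c^2$, and $\Delta$ is monotone on each quarter of the circle. This proves the two bounds.

Since $\int_0^{2\pi}\Delta^{-2}d\phi=2\pi/b$, Legendre's relation gives
$$\int\dot u\,d\nu=\frac{\pi}{4(K-E)}\Big(b-\frac2\pi bKE'\Big)=-\frac{bK'}2.\qquad∎$$

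## 3. Nested point sets

From now on $n$ is large. The finitely many remaining values of $n$ are absorbed by the implied constants. For $1\le j\le n$ put $\alpha_j=j/(n+1)$. A subscript $j$, as in $\nu_j,\mu_j,u_j,G_j$, refers to the objects of Section 2 with $\alpha=\alpha_j$. By (4),
$$b_j\ge(n+1)^{-2},\qquad c_j^2\ge(n+1)^{-1},\qquad K'_j=O(\log n).\tag{8}$$

The next lemma uses a greedy rounding procedure in the spirit of Tijdeman's [15], carried out on a binary tree.

**Lemma 8.** *There are real numbers $y_1,\dots,y_n$, with $|y_i|\le2n+2$ and mutual chordal distances at least $1/(n+1)$, such that*
$$\#\{i\le j:y_i\in J\}=(n+1)\nu_j(J)+O(\log n)$$
*for every $j\le n$ and every arc $J\subset\widehat{\mathbb R}$.*

*Proof.* Choose $D$ with $n+1<2^D\le2n+2$. Bisect the range $-\pi<\phi\le\pi$ repeatedly down to depth $D$, and call the smallest arcs *cells*. Put $m_j=(n+1)\nu_j$ and $m_0=0$. These measures increase with $j$, and $m_j$ has mass $j$. By (5), each cell has $m_j$-mass less than $1$.

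Suppose $y_1,\dots,y_{j-1}$ have been chosen. Call an arc *deficient* if the number of these points in it is less than its $m_j$-mass. The whole circle is deficient, and a deficient arc has a deficient half. So we can descend through deficient dyadic arcs to a cell. This cell contains no earlier point, and we let $y_j$ be its midpoint. The bounds on size and separation follow.

Let $e_j(J)=\#\{i\le j:y_i\in J\}-m_j(J)$. If a dyadic arc $J$ contains $y_j$, then it was deficient, so $e_j(J)<1$. Otherwise $e_j(J)\le e_{j-1}(J)$. Hence $e_j<1$ on all dyadic arcs.

An arc made of whole cells is a union of at most $2D$ dyadic arcs, and so is its complement. The whole circle has $e_j=0$, so $|e_j|\le2D$ on such arcs. For arbitrary arcs, $|e_j|\le2D+2$. ∎

We complete these points by points on the unit circle. Starting at one end, cut the upper arc of $\Gamma_j$ into $\lfloor(n+1-j)/2\rfloor$ consecutive pieces of $(n+1)\eta_j$-mass $1$, leaving a remainder of mass at most $\frac12$. Let $Z_j$ consist of the final endpoints of these pieces, their conjugates, and $y_1,\dots,y_j$.

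The set $Z_j$ has $n$ or $n+1$ points. On any arc of $\mathbb T$, its number of points differs from the $(n+1)\eta_j$-mass by $O(1)$. By (8), its points have mutual chordal distances at least $\frac12(n+1)^{-2}$.

Write $\ell(z,w)=\log\max([z,w],n^{-3})$.

**Lemma 9.** *Uniformly for $j\le n$, complex $z$ and real $x$,*
$$\sum_{w\in Z_j}\ell(z,w)=nV^{\mu_j}(z)+O(\log^2n),\tag{9}$$
$$\sum_{i\le j}G_j(y_i,x)\ge n\lambda_j-O(\log^2n).\tag{10}$$
*Both statements remain true if one term is omitted from the sum.*

*Proof.* We have
$$-\ell(z,w)=\int_0^{3\log n}\mathbf 1\{[z,w]<e^{-t}\}\,dt.$$
A chordal disc meets each of $\widehat{\mathbb R}$ and $\mathbb T$ in an arc. So the number of points of $Z_j$ in such a disc is its $(n+1)\mu_j$-mass plus $O(\log n)$.

A disc of radius $s$ has $\mu_j$-mass $O(s)$. This shows that
$$V^{\mu_j}(z)=O(1),\qquad\int\ell(z,w)\,d\mu_j(w)=V^{\mu_j}(z)+O(n^{-3}).\tag{11}$$
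Now (9) follows by integration in $t$.

With the notation of Lemma 6, the sum in (10) is at least
$$\int_0^{3\log n}\#\{i\le j:y_i\in J_t\}\,dt=(n+1)\int_0^{3\log n}\nu_j(J_t)\,dt+O(\log^2n).$$
By Lemma 6 and (8), the last integral is $\lambda_j+O(n^{-2})$. This proves (10).

Omitting a point changes each of the counts above by at most one. ∎

## 4. Polynomials with prescribed real roots

For a real polynomial $P$ of degree at most $n$, let $\|P\|$ be the Euclidean norm of its coefficient vector, and let $\|P\|_\infty=\max_{\mathbb T}|P|$. Then $\|P\|\le\|P\|_\infty\le\sqrt{n+1}\,\|P\|$.

If $x_1,\dots,x_s$ are among the real roots of $P$, then
$$\log|P(y)|\le\log\|P\|_\infty+ng_j(y)-\sum_{l=1}^sG_j(y,x_l).\tag{12}$$
This is the Bernstein–Walsh inequality with roots. It holds because $\log|P|-ng_j+\sum_lG_j(\cdot,x_l)$ is subharmonic in $\Omega_j$ and is at most $\log\|P\|_\infty$ on $\Gamma_j$.

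**Lemma 10.** *If $P$ has at least $k$ real roots, then*
$$\sum_{i\le k}\log|P(y_i)|\le k\log\|P\|_\infty+n\sum_{i\le k}u_k(y_i)+O(k\log^2n).$$

*Proof.* Apply (12) with $j=s=k$ at $y=y_1,\dots,y_k$, and add. Use (10) once for each root, and recall that $u_k=g_k-\lambda_k$ on $\mathbb R$. ∎

For $1\le i\le j\le n$ define
$$M_{i,j}=\max\{P(y_i):\ \|P\|\le1,\ P(y_l)=0\text{ for all }l\le j,\ l\ne i\}.$$

**Lemma 11.** *We have $\log M_{i,j}=nu_j(y_i)+O(\log^2n)$.*

*Proof.* The upper bound follows from (12) and from (10) with $x=y_i$ and the term of index $i$ omitted.

For the lower bound, let $Z=Z_j\setminus\{y_i\}$ and
$$P(z)=A\prod_{w\in Z}\frac{z-w}{\sqrt{1+|w|^2}},\qquad A>0.$$
This is a real polynomial of degree $n-1$ or $n$, and
$$\log|P(z)|=\log A+\sum_{w\in Z}\log[z,w]+\tfrac12|Z|\log(1+|z|^2).$$
We have $\log[z,w]\le\ell(z,w)$, with equality when $z=y_i$ and $w\in Z$. Also $\log(1+|z|^2)=O(\log n)$ for $z\in\mathbb T\cup\{y_i\}$. By (6) and (9), we can choose $A$ so that
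$$\log|P|\le nu_j+O(\log^2n)\ \text{ on }\mathbb T,\qquad\log|P(y_i)|=nu_j(y_i)+O(\log^2n).$$
Since $u_j\le0$ on $\mathbb T$, we get $\log\|P\|\le O(\log^2n)$. Normalizing $\pm P$ proves the lemma. ∎

The rate function appears when we compare the two natural sizes of a polynomial at $y_i$, namely $e^{nu_k(y_i)}$ and $e^{nu_i(y_i)}$.

**Lemma 12.** *For $1\le k\le n$,*
$$n\sum_{i\le k}\big(u_k(y_i)-u_i(y_i)\big)=-n^2\Psi(k/n)+O(k\log^2n).$$

*Proof.* The left side equals
$$n\int_{\alpha_1}^{\alpha_k}\ \sum_{i\le(n+1)\alpha}\dot u(y_i)\,d\alpha,$$
where $\dot u$ is taken at the parameter $\alpha$.

If $\alpha_j\le\alpha<\alpha_{j+1}$, then $(n+1)(\nu-\nu_j)$ is a positive measure of mass less than $1$. By Lemma 8, the counting measure of the points in the inner sum therefore differs from $(n+1)\nu$ by $O(\log n)$ on every arc. Integration by parts, Lemma 7 and (8) show that the inner sum is
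$$-(n+1)\lambda(\alpha)+O(\log^2n).$$
Since $\Psi'=\lambda$, the left side of the lemma is
$$-n(n+1)\big(\Psi(\alpha_k)-\Psi(\alpha_1)\big)+O(k\log^2n).$$
By the last bound in (4), the first term differs from $-n^2\Psi(k/n)$ by $O(k\log n)$. ∎

## 5. The tail estimates

Fix $1\le k\le n$, and identify polynomials with their coefficient vectors. Let $T:\mathbb R^{n+1}\to\mathbb R^k$ be the evaluation map
$$TP=(P(y_1),\dots,P(y_k)).$$
The distance from the $i$th row of $T$ to the span of the preceding rows is $M_{i,i}$. Therefore
$$\mathcal J:=\sqrt{\det TT^{\mathsf T}}=\prod_{i\le k}M_{i,i}.$$
Put $\varepsilon_i=e^{nu_k(y_i)}$. Lemmas 11 and 12 give
$$\log\frac{\varepsilon_1\cdots\varepsilon_k}{\mathcal J}=-n^2\Psi(k/n)+O(k\log^2n).\tag{13}$$

The random vector $Tf$ has density
$$\varrho(w)=\frac1{\mathcal J}\int_{T^{-1}(w)}\prod_{l=0}^np(a_l),\tag{14}$$
where the integral is with respect to Lebesgue measure on the fibre.

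**Proposition 13.** *Under (H), $\log\mathbb P(N_n\ge k)\le-n^2\Psi(k/n)+O(k\log^2n)$.*

*Proof.* By the Cauchy–Binet formula, some $k\times k$ minor of $T$ has absolute value at least $\mathcal J\binom{n+1}k^{-1/2}$. Conditioning on the coefficients outside this minor shows that, almost everywhere,
$$\varrho\le e^{O(k\log n)}/\mathcal J.$$

By (H), we have $\max_l|a_l|\le n^{4/\delta}$ outside an event of probability at most $e^{-n^3}$. That probability is negligible, since $\Psi$ is bounded.

Suppose that this bound on the coefficients holds and that $N_n\ge k$. Put $X_i=f(y_i)/\varepsilon_i$. By (12) with no roots, and by Lemma 10,
$$|X_i|\le\|f\|_\infty e^{n\lambda_k}\le e^{n^2},\qquad\prod_{i\le k}|X_i|\le B,$$
where $B\ge1$ is deterministic and $\log B=O(k\log^2n)$. Let $\vartheta=1-n^{-2}$. The set of vectors $X\in\mathbb R^k$ satisfying these inequalities has volume at most
$$B^{\vartheta}\Big(\int_{|x|\le e^{n^2}}|x|^{-\vartheta}dx\Big)^k\le B\,(2en^2)^k.$$
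The probability of our event is thus at most $e^{O(k\log^2n)}\varepsilon_1\cdots\varepsilon_k/\mathcal J$. Now apply (13). ∎

*Proof of Theorem 1.* It remains to prove the lower bound. We first bound $\varrho$ from below near the origin.

By Prékopa's theorem, marginals of log-concave functions are log-concave. So $\varrho$ is log-concave and even, and it is maximal at $0$. Let $v$ be the variance of a coefficient. With probability at least $\frac12$, the projection of $f$ on the row space of $T$ lies in the ball of radius $\sqrt{2kv}$. The image of that ball under $T$ has volume $e^{O(k)}\mathcal J$. Hence
$$\varrho(0)\ge e^{-O(k)}/\mathcal J.$$

If $\|P\|\le r/2$, restrict the integral (14) to the ball of radius $r/2$ about $P$. By (H), this gives $\varrho(TP)\ge e^{-O(n\log n)}/\mathcal J$. Log-concavity, in the form $\varrho(tw)\ge\varrho(0)^{1-t}\varrho(w)^t$ with $t=n^{-2}$, now yields
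$$\varrho(TP)\ge e^{-O(k)}/\mathcal J\qquad\text{whenever }\|P\|\le r/(2n^2).\tag{15}$$

Let $Q_i$ be a polynomial attaining $M_{i,k}$. Choose signs $s_i$ that alternate when $y_1,\dots,y_k$ are listed in increasing order. The polynomials
$$\frac r{2n^3}\sum_{i\le k}s_it_iQ_i,\qquad0<t_i<1,$$
satisfy the condition in (15). Their images under $T$ fill a box of volume
$$\prod_{i\le k}\frac{rM_{i,k}}{2n^3}=e^{O(k\log^2n)}\,\varepsilon_1\cdots\varepsilon_k,$$
by Lemma 11. If $Tf$ lies in this box, then $f$ changes sign at least $k-1$ times. By (13) and (15),
$$\log\mathbb P(N_n\ge k-1)\ge-n^2\Psi(k/n)-O(k\log^2n).\tag{16}$$

For $k<n$, apply (16) with $k+1$ in place of $k$. By (4), this changes $n^2\Psi$ by $O(k\log n)$. For $k=n$, note that $N_n\ge n-1$ implies $N_n=n$. ∎

*Proof of Theorem 2.* The upper bound is Proposition 13. For the lower bound, note that $Z_k$ has exactly $n$ points, because $k\equiv n\pmod 2$. Exactly $k$ of them are real. Write $\mu=\mu_k$, and put
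$$t_0=A\prod_{w\in Z_k}(1+|w|^2)^{-1/2},\qquad\log A=-n\Big(\sup_{\mathbb T}V^\mu+\tfrac12\log2\Big)-C_1\log^2n.$$

Consider the real polynomials with leading coefficient in $[t_0,2t_0]$ whose roots are obtained by moving each point of $Z_k$ by at most $n^{-4}$. Real points are moved along $\mathbb R$, and conjugate pairs are kept conjugate. By the separation of $Z_k$, all these polynomials have exactly $k$ real roots.

Such a move changes each value $\ell(z,w)$ by $O(1/n)$. So if the constant $C_1$ is large enough, (9) shows that these polynomials are bounded by $r$ on $\mathbb T$. Their coefficients then lie in $[-r,r]$.

The change of variables from the leading coefficient $t$ and the roots $z_1,\dots,z_n$ to the coefficients has Jacobian
$$2^{(n-k)/2}\,t^n\prod_{i<l}|z_i-z_l|.$$
Using (H) and the separation of $Z_k$ again, we obtain
$$\mathbb P(N_n=k)\ge e^{-O(n\log n)}\,t_0^{n+1}\prod_{\{w,w'\}\subset Z_k}|w-w'|\ge e^{-O(n\log n)}A^{n+1}\prod_{\{w,w'\}\subset Z_k}[w,w'],$$
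where the products run over unordered pairs of distinct points.

By (9), then (11) and (9) once more,
$$\sum_{w,w'\in Z_k}\ell(w,w')=n\sum_{w\in Z_k}V^\mu(w)+O(n\log^2n)=-n^2\mathcal E(\mu)+O(n\log^2n).$$
The diagonal terms contribute $O(n\log n)$, and off the diagonal $\ell(w,w')=\log[w,w']$. Therefore
$$\log\mathbb P(N_n=k)\ge-n^2I(\mu_k)-O(n\log^2n).$$
By Theorem 4, $I(\mu_k)=\Psi(\alpha_k)\le\Psi(k/n)$. This completes the proof. ∎

## 6. The limit shape

We use the following consequence of the theorem of Butez and Zeitouni [4]. It was not needed for Theorems 1 and 2.

*Under (H), let $L_n$ be the empirical measure of the roots of $f$. For every weakly closed set $F$ of probability measures on $\mathbb C$,*
$$\limsup_{n\to\infty}n^{-2}\log\mathbb P(L_n\in F)\le-\inf_F I.$$

Their rate function equals $I$ on measures invariant under conjugation, and is infinite elsewhere.

*Proof of Theorem 3.* Let $\mathcal O$ be a weakly open neighborhood of $\mu_\alpha$. Since $\mathbb R$ is closed in $\mathbb C$, the set
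$$F=\{\mu:\mu(\mathbb R)\ge\alpha\}\setminus\mathcal O$$
is weakly closed.

For probability measures, convergence in energy implies weak convergence. Hence $\mathcal E(\mu-\mu_\alpha)$ is bounded away from zero on the measures of finite energy in $F$. Theorem 4 gives $\inf_FI>\Psi(\alpha)$.

On the other hand, Theorem 2 and the continuity of $\Psi$ give
$$\mathbb P(N_n\ge\alpha n)\ge\exp\big(-n^2\Psi(\alpha)-o(n^2)\big).$$
Dividing the two estimates shows that $\mathbb P(L_n\notin\mathcal O\mid N_n\ge\alpha n)\to0$. ∎

## 7. Concluding remarks

### 7.1. The logarithmic range

Theorem 1 is valid for every $k$, but its main term dominates its error term only when $k\gg\log^3n$. We have not determined the tail for smaller $k$. We expect the asymptotic formula $-\pi^2k^2/(16\log(n/k))$ to hold as soon as $k/\log n\to\infty$ and $k/n\to0$. For $k$ of order $\log n$ a different rate function must appear, since it has to vanish at the mean.

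### 7.2. Discrete coefficients

Some assumption such as (H) is necessary. A polynomial with coefficients $\pm1$ has $O(\sqrt n)$ real roots [2], so Theorem 2 fails for that model. It would be interesting to find its upper tail for $k\ll\sqrt n$. The deterministic estimates of Section 4 still apply there, but the density bound in Proposition 13 would have to be replaced by an arithmetic small-ball estimate.
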